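# Rigid Matrices of Polynomial Rank from Matrix Multiplication Verification

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the construction of rigid matrices with an NP oracle. For every finite field, we give constants $\varepsilon,\delta>0$ and a deterministic polynomial-time algorithm with an NP oracle that, for every large $n$, outputs an $n\times n$ matrix differing in $\delta n^2$ entries from every matrix of rank at most $n^{\varepsilon}$. The best previous rank was $n^{\Omega(1/\log\log n)}$, due to Bhangale, Harsha, Paradise, and Tal (FOCS, 2020). As a consequence, $\mathsf{E}^{\mathsf{NP}}$ contains a function whose approximating polynomials over $\mathbb F_2$ must have linear degree, which is optimal.

Our main tool is a constant-query proof system for verifying thin matrix products, whose size is linear in the number of entries of the product. We build it from sparse error-correcting codes. It lets us repeat a constant-factor speedup, where earlier constructions needed a polylogarithmic speedup in one step.

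## 1 Introduction

The *rigidity* $\mathcal R_r(M)$ of a matrix $M$ is the least number of entries that must be changed to bring its rank down to $r$. Valiant [Val77] introduced rigidity as a route to circuit lower bounds. Razborov [Raz89] connected the regime $\mathcal R_r(M)=\Omega(n^2)$ to communication complexity. A random matrix is very rigid, and the challenge is to find one without randomness. The classical polynomial-time constructions give $\Omega(\frac{n^2}{r}\log\frac nr)$, which at rank $r=n^\varepsilon$ is a polynomially small fraction of the entries.

Alman and Chen [AC19] showed that an NP oracle helps a great deal. Bhangale, Harsha, Paradise, and Tal [BHPT20] pushed their method to rigidity $\Omega(n^2)$ at rank $n^{\Omega(1/\log\log n)}$. Polynomial rank has remained open, and has even served as a barrier. In their work on *Matrix Multiplication Verification* (MMV), the problem of deciding whether $AB=C$, Bennett, Gajulapalli, Golovnev, and Warton [BGGW23] argued against SETH-hardness of matrix multiplication in this way. They showed that such hardness would either refute NSETH or produce matrices rigid for polynomial rank, infinitely often, in quasi-polynomial time with an NP oracle.

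In this work we reach polynomial rank unconditionally, by means of a new way to verify matrix products.

| Construction | Resources | Rank $r$ | Rigidity |
|---|---|---|---|
| [Fri93, SSS97] | $\mathsf P$ | $\log^2 n\le r\le n/2$ | $\Omega(\frac{n^2}{r}\log\frac nr)$ |
| [GT16] | $O(n)$ random bits | $r\ge\sqrt n$ | $\Omega(\frac{n^3}{r^2\log n})$ |
| [AC19] | $\mathsf P^{\mathsf{NP}}$, infinitely many $n$ | $2^{(\log n)^{1/4-\gamma}}$ | $\Omega(n^2)$ |
| [BHPT20] | $\mathsf{FNP}$, infinitely many $n$ | $n^{\Omega(1/\log\log n)}$ | $\Omega(n^2)$ |
| [HV21] | $\mathsf P^{\mathsf{NP}}$ | $n^{\Omega(1/\log\log n)}$ | $(\frac12-\gamma)n^2$ |
| **Theorem 1.1** | $\mathsf P^{\mathsf{NP}}$ | $n^{\Omega(1)}$ | $(\frac12-\gamma)n^2$ |

*Table 1: Rigid $n\times n$ matrices over $\mathbb F_2$. Here $\gamma>0$ is an arbitrarily small constant.*

### 1.1 Our Results

#### 1.1.1 Rigid Matrices

**Theorem 1.1 (Rigidity for polynomial rank).** *For every finite field $\mathbb F$ there are constants $\varepsilon,\delta>0$ and a deterministic polynomial-time algorithm with an NP oracle that, on input $1^n$ for every sufficiently large $n$, outputs $M\in\mathbb F^{n\times n}$ with*
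$$\mathcal R_{n^\varepsilon}(M)\ge\delta n^2 .$$
*Over $\mathbb F_2$, every constant $\delta<1/2$ is achieved for some $\varepsilon>0$.*

The number of changes is optimal up to a constant factor, and so is the logarithm of the rank. The exponent $\varepsilon$ is very small. The rank is below both the ranks in the barrier of [BGGW23] and the nearly linear rank that Valiant's program needs. It is enough for the following bounds.

**Corollary 1.2.** *For every $\gamma>0$ there are $\kappa>0$ and $f\in\mathsf E^{\mathsf{NP}}$ such that, for all large $m$, no polynomial over $\mathbb F_2$ of degree at most $\kappa m$ agrees with $f$ on more than a $1/2+\gamma$ fraction of $\{0,1\}^m$. Moreover, for every fixed $h\ge2$, depth-$h$ $\mathsf{AC}^0[\oplus]$ circuits for $f$ have size $2^{\Omega(m^{1/(h-1)})}$.*

Viola [Vio20] proved bounds of this kind with $m/\log^2m$ in place of $m$. Our degree bound is optimal up to the constant, and our size bound matches the classical bound for parity against $\mathsf{AC}^0$.

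#### 1.1.2 Verification

Freivalds's algorithm [Fre79] reads the whole claimed product. Our test reads a constant number of symbols of a short proof.

**Theorem 1.3 (Linear-size local verification, informal).** *For every $D$ there are $m_1,m_2$ with $K=m_1m_2\le\operatorname{poly}(D)$ and a test for products of $A\in\mathbb F_p^{m_1\times D}$ and $B\in\mathbb F_p^{D\times m_2}$ with the following properties.*

1. *A proof has length $O(K)$ and contains the claimed product.*
2. *The test makes one of $O(K)$ checks, chosen at random. Each check reads four proof symbols, one linear form in $A$, and one linear form in $B$.*
3. *The honest proof passes every check. If $K/D$ designated proof symbols are right and half of the claimed product is wrong, then a constant fraction of the checks fail.*

The hidden constants do not depend on $D$, and our application rests on this.

**Techniques.** We follow the algorithmic method [Wil13, AC19, BHPT20]. Write a probabilistically checkable proof (PCP) for a computation of length $N^2$ as a matrix. If the matrix is close to rank $r$, a verifier can guess the approximation in factored form. It then has to decide whether a low-rank matrix of violated constraints is sparse or dense. This is a gap version of the *Matrix Product Sparsity Problem* of [BGGW23]. Solving it quickly contradicts a time hierarchy theorem.

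The counting algorithm of Chan and Williams [CW16] saves a factor $N^{\Omega(1/\log r)}$ on this problem, while the PCP loses a polylogarithmic factor. This is the source of the $\log\log n$ in earlier work. At polynomial rank the saving is only a constant.

We take a constant saving $O(\log N)$ times. By thresholding over the neighborhoods of an expander, we can shrink the matrix by any constant factor and keep its gap. This raises its rank to $D=r^{O(1)}$. To lower the rank again, we verify the new product with Theorem 1.3 and guess a rank-$r$ approximation to *that* proof. The new matrix of violations has rank $2r$. Since the overhead of Theorem 1.3 is independent of $D$, we can shrink by more than we lose. If some approximation does not exist, we have found a rigid matrix.

Theorem 1.3 comes from an identity for thin matrix multiplication (Section 3). It writes each entry of $AB$ as one product of linear forms plus a constant number of auxiliary bilinear forms. There are far fewer auxiliary forms than entries, and they are written in the same way in turn. The geometric decay pays for a constant number of rounds of gap amplification at each level (Section 4).

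### 1.2 Related Work

**Rigidity.** The closest work is [BHPT20], which introduced rectangular PCPs. Lemma 5.2 below is a simple rectangular PCP that tolerates long inputs. Chen, Lyu, and Williams [CLW20] made the algorithmic method work for all large $n$, using the hierarchy theorem of Fortnow and Santhanam [FS16]. Our final diagonalization is theirs. Chen and Lyu [CL21] and Huang and Viola [HV21] obtained distance close to $1/2$ at subpolynomial rank. Without an oracle, Alman [Alm26] recently proved rigidity of the Walsh–Hadamard matrix at superlogarithmic rank.

**Thin products.** Brockett and Dobkin [BD76] and Coppersmith [Cop82] gave the first near-quadratic algorithms for thin products, and Lee [Lee26] showed that their bilinear rank is quadratic. Alman and Vassilevska Williams [AV26] gave a data structure that returns one entry in time $D^{\gamma}$ after subquadratic preprocessing. We need each entry to depend on only constantly many values.

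Our identity uses Pan's trilinear aggregation [Pan78], codes with disjoint recovery sets [FVY15], and a layered structure like Spielman's [Spi96]. The idea of superposing products on a shared output and then separating them is adapted from the proof that $\omega\le9/4$ [Ope26].

**Verification.** Lemma 4.2 adapts Dinur's gap amplification [Din07], with walks of random length as in [RS07]. For general circuits, the shortest constant-query PCPs we know of have length $O(n\log n)$ [GJ26], which is too long for our iteration. We do not derandomize Freivalds's algorithm for square matrices. Over the reals, Chen [Che26] showed that deterministic verification has the same arithmetic exponent as multiplication.

### 1.3 Open Questions

The main question is how far the rank can be raised. Our argument needs a large constant power of the rank to stay below $n$, so Valiant's regime calls for a different idea. It would also be interesting to handle the real numbers, where a low-rank approximation need not have a short description.

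## 2 Preliminaries

We fix a prime $p$ and put $\mathbb F=\mathbb F_p$. Constants may depend on $p$, and $\tilde O$ hides polylogarithmic factors. We write $\operatorname{wt}(x)$ for the *fraction* of non-zero entries of a vector or matrix $x$.

Lists may have repetitions. To form the *mixture* of $j$ non-empty lists, the longest of length $s$, repeat each a whole number of times to a length in $[s,2s]$ and concatenate. Each list then fills at least a $1/(2j-1)$ fraction of the result.

### 2.1 Matrix Products

A matrix is *factored with width $r$* if it is given as a product with inner dimension $r$. Selecting, repeating, or linearly combining rows or columns preserves the width. Sums and stacking add widths, and entrywise products multiply them. Since every function $\mathbb F^a\to\mathbb F$ is a polynomial, we get the following.

**Fact 2.1.** *Let $a$ be a constant and $r\ge2$. Applying a function $\mathbb F^a\to\mathbb F$ entrywise to $a$ factored $n_1\times n_2$ matrices of width $r$ gives a factored matrix of width $r^{O(a)}$, in time $\tilde O((n_1+n_2)r^{O(a)})$. The function may vary from row to row.*

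**Theorem 2.2 ([Cop82]; see [Wil14]).** *An $n\times n^{0.1}$ matrix and an $n^{0.1}\times n$ matrix over $\mathbb F$ can be multiplied in time $\tilde O(n^2)$.*

### 2.2 Graphs and Codes

A *$\lambda$-expander* is a regular undirected multigraph whose random walk matrix $W$ has all non-trivial eigenvalues in $[-\lambda,\lambda]$. For $\lambda\le1/2$, such graphs can be built in polynomial time on any number of vertices, with a degree $\lambda^{-O(1)}$ that depends only on $\lambda$ [HLW06]. If $f$ takes values in $[0,1]$ and has mean $\mu$, then
$$\mathbb E\,(Wf-\mu)^2\le\lambda^2\mu,\qquad \mathbb E\,[f\cdot W^tf]\le\mu^2+\lambda^t\mu(1-\mu).\tag{1}$$

A *good code* is a linear code with constant rate and constant relative distance. Good codes over every fixed finite field can be built in polynomial time [Jus72].

**Theorem 2.3 ([LU95]).** *For every prime $q$ and odd $j\ge3$, there is an explicit $q$-regular bipartite graph with $q^j$ vertices on each side and girth at least $j+5$.*

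### 2.3 Proof Systems

**Theorem 2.4 ([BLR93]).** *A function $f$ from a finite $\mathbb F$-vector space to $\mathbb F$ is within relative distance $O(\Pr_{x,y}[f(x+y)\ne f(x)+f(y)])$ of a linear function.*

**Theorem 2.5 ([PS94]).** *Let $\mathbb K$ be a finite field, $d\le|\mathbb K|/50$, and $\gamma\le1/100$. Suppose that $T_1,T_2:\mathbb K^2\to\mathbb K$ differ on at most a $\gamma$ fraction of points, and that every row of $T_1$ and every column of $T_2$ has degree at most $d$. Then a polynomial of degree at most $d$ in each variable agrees with both outside an $O(\gamma)$ fraction of points.*

**Theorem 2.6 (PCPs of proximity [BS08, Din07]).** *For every $\gamma>0$ there is $\kappa>0$ such that a Boolean circuit of size $s$ can be turned, in polynomial time, into $\tilde O(s)$ constraints, each on $O(1)$ input bits and auxiliary bits. Every accepted input extends to an assignment satisfying all constraints. If an assignment violates less than a $\kappa$ fraction, its input part is $\gamma$-close to an accepted input.*

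We also use two standard simulations [GS89, PF79]. First, $t$ steps of a nondeterministic RAM can be simulated by $\tilde O(t)$ steps of a nondeterministic multitape machine that is *oblivious*: its head positions depend only on the time and the input length. Second, $t$ steps of a multitape machine can be simulated by a circuit of size $\tilde O(t)$.

## 3 A Local Identity for Thin Matrix Multiplication

Let $A$ and $B$ be $m_1\times D$ and $D\times m_2$ matrices of variables. A *form* is a bilinear form in $(A,B)$. A *product* is a form $\alpha(A)\beta(B)$ with $\alpha,\beta$ linear, possibly zero.

**Definition 3.1.** A *$(d,\rho)$-cascade of depth $k$* is a sequence of non-empty lists of forms $\mathcal F_0,\dots,\mathcal F_k$ with $|\mathcal F_i|\le\rho^i|\mathcal F_0|$. For $i<k$, each member of $\mathcal F_i$ is written as a product plus a linear combination of at most $d$ members of $\mathcal F_{i+1}$.

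**Theorem 3.2.** *For every sufficiently small $\rho>0$ there is $d=O(\log(1/\rho))$ such that the following holds. Given $D=2^k\ge2$, one can construct in time $D^{O_\rho(1)}$ dimensions $m_1,m_2\ge D$ and a $(d,\rho)$-cascade of depth $k$ in which $\mathcal F_0$ lists the entries of $AB$.*

The proof uses two codes. The first spreads the $D$ summands of each inner product over disjoint places. The second absorbs the cross terms that appear when all summands in one place are merged into one product.

Throughout this section, $w$ is an integer with $21/\rho\le w=O(1/\rho)$ and $w+1$ prime, and $\tau=3/w$.

### 3.1 Spreading the Summands

Consider layers $R=R_0\sqcup\dots\sqcup R_k$ in which each node of $R_i$, for $i<k$, has three *parents* in $R_{i+1}$. Given values $Z_v$ on the nodes, define
$$P_v=Z_v+\sum_{f\text{ a parent of }v}P_f ,\tag{2}$$
and let $\Gamma$ be the linear map $Z\mapsto(P_h)_{h\in R_0}$.

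**Lemma 3.3.** *In time $w^{O(k)}$ one can construct such layers, with $|R_i|=\tau^i|R_0|$ and $w^{4k}\le|R_i|\le w^{O(k)}$, and vectors $u_{h,t}\in\mathbb F^R$ for $h\in R_0$ and $t\in[D]$. They satisfy $\Gamma u_{h,t}=e_h$, and for each $h$ the $D$ vectors $u_{h,t}$ have pairwise disjoint supports.*

*Proof.* For $f\notin R_0$, define the *check* $\chi_f=e_f-\sum_v e_v$, where $v$ ranges over the children of $f$. For $Z=\chi_f$ the solution of (2) is $P=e_f$, so $\Gamma\chi_f=0$. Also $\Gamma e_h=e_h$ for $h\in R_0$.

We first make the incidence graph between nodes and checks have girth greater than $4k$. Start with $w^k$ nodes in layer $0$. Form each next layer by splitting the current one into groups of $w$ and giving each group three new parents. The incidence graph is bipartite with maximum degree $w+1$, so we can properly color its edges with $w+1$ colors.

Take the graph of Theorem 2.3 with $q=w+1$ and $j=4k+1$, and split it into $w+1$ perfect matchings. Replace every node by a copy of its left side, every check by a copy of its right side, and every edge of color $a$ by the $a$th matching. Each new check again has one parent and $w$ children. Each new node outside layer $0$ is the parent in exactly one check, and each new node outside layer $k$ has three parents. A cycle projects to a closed non-backtracking walk in the graph of Theorem 2.3, so the girth exceeds $4k$.

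Now identify $t$ with $(t_1,\dots,t_k)\in\{1,2\}^k$, and start from the vector $e_h$. In step $j$, each node $v$ in the current support considers the checks of its three parents, omitting the check through which it entered the support. At least two remain. We add the multiple of the $t_j$th one that cancels the entry at $v$. After $j$ steps the support lies in layers $0,\dots,j$, so $k$ steps are possible. Let $u_{h,t}$ be the result.

Adding checks does not change the image under $\Gamma$, so $\Gamma u_{h,t}=e_h$. Each node in the support after step $j$ ends a non-backtracking walk of length $2j$ from $h$. By the girth bound, the node determines this walk, and the walk determines $t_1,\dots,t_j$. So the process is well defined and the final supports are disjoint. ∎

### 3.2 Absorbing the Cross Terms

Put $\eta=\tau^2/400$, and let $b=O(\log(1/\tau))$ be the least even integer with $\binom b{b/2}\ge6/\eta$. Set
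$$q=\lceil b/\tau\rceil,\qquad\Omega=[q]^b,\qquad L=\lceil\eta^{-1}\log_2|R_0|\rceil .$$
For small $\rho$ we have $2k\le L\le|R_i|$ for every $i$.

A point of $\Omega^\ell$ consists of $\ell$ *blocks* of $b$ coordinates each. A *term* is a map from $\Omega^\ell$ to forms that ignores at least one coordinate of every block, apart from at most $\eta L$ *exceptional* blocks. An *$\ell$-array* is a map given as a sum of terms, and its values are its *entries*. Fixing one block of an $\ell$-array gives an $(\ell-1)$-array.

**Lemma 3.4.** *Let $L/2\le\ell\le L$. From a list of at least $L$ $\ell$-arrays one can construct a list of at least $L$ $(\ell-1)$-arrays, with at most $6\tau$ times as many entries in total, such that every old entry is a linear combination of at most $b+4$ new entries.*

*Proof.* We need a parity-check matrix $H$ with $\lceil\tau\ell\rceil$ rows, $\ell$ columns, and at most four non-zero entries per column, in which any set of at most $\eta L$ columns is independent. Let each column be a sum of four independent random unit vectors. If $t$ columns form a minimal dependent set, then no row is hit exactly once, so their $4t$ hits lie within $2t$ rows. For $t\le\eta L\le\tau^2\ell/200$, the probability that this happens for some $t$ columns is at most
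$$\binom\ell t\binom{\lceil\tau\ell\rceil}{2t}\Big(\frac{2t}{\lceil\tau\ell\rceil}\Big)^{4t}\le\Big(\frac{4e^3t}{\tau^2\ell}\Big)^t\le0.41^t .$$
These bounds sum to less than $1$. The union bound has $2^{O(L)}$ events, so the method of conditional expectations finds $H$ in time $2^{O(L)}$.

Split the arrays into groups of $\ell$, padding with zero arrays. This at most doubles their number. Consider a group $X_1,\dots,X_\ell$ and a term $T$ of $X_g$. The columns of $H$ indexed by the exceptional blocks of $T$ are independent. So there is a row vector $y(T)$ such that $x(T):=e_g-y(T)H$ vanishes at these indices. Summing over all terms in the group gives, for each $l\in[\ell]$,
$$X_l=\sum_Tx(T)_l\,T+\sum_fH_{f,l}\Big(\sum_Ty(T)_f\,T\Big).$$

Every term that contributes to the first sum ignores a coordinate of block $l$. So this sum splits into $b$ arrays, the $a$th of which ignores coordinate $a$ of block $l$. Fixing the rest of that block turns each of them into $|\Omega|/q$ new arrays. Each array in parentheses becomes $|\Omega|$ new arrays when we fix its first block.

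An entry of $X_l$ is thus a combination of at most $b+4$ new entries. The group yields $(\ell b/q+\lceil\tau\ell\rceil)|\Omega|$ new arrays. This number lies between $\ell$ and $3\tau\ell|\Omega|$, and each new array is smaller by a factor $|\Omega|$. ∎

### 3.3 Proof of Theorem 3.2

Assign to each $h\in R_0$ a word $c(h)\in\binom{[b]}{b/2}^L$ so that any two words agree in at most $\eta L$ positions. A random word agrees with a fixed one in more than $\eta L$ positions with probability at most $(e/6)^{\eta L}<1/|R_0|$, so a greedy choice succeeds.

For $z\in\Omega^L$, let $I_h(z)$ consist of the coordinates that $c(h)$ selects in each block, and let $J_h(z)$ consist of the others. Set $m_2=q^{bL/2}$ and $m_1=|R_0|m_2$. Then $(h,z)\mapsto((h,I_h(z)),J_h(z))$ is a bijection onto the positions of $AB$. Define
$$Z_v(z)=\sum_{h,t}u_{h,t}(v)\,A_{(h,I_h(z)),\,t}\,B_{t,\,J_h(z)},$$
and define $P_v(z)$ by (2). Since $\Gamma u_{h,t}=e_h$, the form $P_h(z)$ is the entry of $AB$ that corresponds to $(h,z)$.

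For given $v$ and $h$, at most one $t$ contributes to $Z_v$. So $Z_v=\sum_h\alpha_{v,h}\beta_{v,h}$, where $\alpha_{v,h}(z)$ is a linear form in $A$ determined by $I_h(z)$, and $\beta_{v,h}(z)$ is a linear form in $B$ determined by $J_h(z)$. Therefore
$$P_v=\Big(\sum_h\alpha_{v,h}\Big)\Big(\sum_h\beta_{v,h}\Big)-X_v+\sum_{f\text{ a parent of }v}P_f,\qquad X_v:=\sum_{h\ne h'}\alpha_{v,h}\beta_{v,h'}.\tag{3}$$
If $c(h)_l\ne c(h')_l$, then $c(h')_l\setminus c(h)_l$ is non-empty, and $\alpha_{v,h}\beta_{v,h'}$ ignores these coordinates of block $l$. So $X_v$ is an $L$-array.

For each $j<k$, apply Lemma 3.4 repeatedly, $k-j$ times, starting from $(X_v)_{v\in R_j}$. Let $\mathcal F_i$ consist of the forms $P_v(z)$ with $v\in R_i$ and, for each $j<i$, the entries obtained from $R_j$ after $i-j$ applications. By (3) and Lemma 3.4, these lists have the required expressions with $d=b+7$. Moreover,
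$$|\mathcal F_i|\le\sum_{j\le i}\tau^j(6\tau)^{i-j}|\mathcal F_0|\le(7\tau)^i|\mathcal F_0|\le\rho^i|\mathcal F_0| .$$

Finally, $L=O_\rho(k)$, and every term that arises is a multiple of a restriction of an original term. After collecting like terms, all objects have size $D^{O_\rho(1)}$ and are computed in that time. ∎

## 4 Local Verification of Thin Products

**Definition 4.1.** A *system* consists of a set $V$ of variables, a form $F_v$ for each $v\in V$, and a non-empty list of *tests*. A test is a linear combination $T(y)$ of at most four variables $y_v$ such that $T(F)$ is a specified product $\alpha_T(A)\beta_T(B)$. The *size* of the system is the number of variables plus the number of tests. For $e\in\mathbb F^V$, let $\nu(e)$ be the fraction of tests with $T(e)\ne0$.

For given matrices $A,B$, the honest proof is $F(A,B)$. A proof $y=F(A,B)+e$ violates the equation $T(y)=\alpha_T(A)\beta_T(B)$ exactly when $T(e)\ne0$. So soundness is a statement about the error $e$ alone.

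### 4.1 Gap Amplification

**Lemma 4.2.** *There are constants $C_0,c_0>0$ with the following property. Let $\Sigma$ be a system of size at most $s$, and let $U$ be a non-empty list of at most $s$ of its variables. In polynomial time one can construct a system $\Sigma'$ of size at most $C_0s$ that contains the variables of $\Sigma$, with the same forms. For every error $e'$ of $\Sigma'$ with $\nu':=\nu(e')\le c_0$, there is an error $e$ of $\Sigma$ with*
$$\nu(e)\le\nu'/2\qquad\text{and}\qquad\operatorname{wt}((e'-e)|_U)\le C_0\nu' .$$

*Proof.* Let $\Lambda$ be a large constant. Hidden constants do not depend on $\Lambda$ unless indicated.

*The graph.* The vertices are the entries of the mixture of the test list and $U$. The *scope* of a vertex is its set of at most four variables. Place a $\frac12$-expander on all vertices. For each variable, place another on the vertices whose scope contains it. Add loops to make the degree five times that of one expander. The result is a $0.9$-expander.

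A *labeling* $\sigma$ gives each vertex an assignment to its scope, on which its test, if it has one, vanishes. An edge is *bad* if its two labels differ on a common variable. Let $\phi$ be the fraction of bad edges, and let $e_v$ be the most common value that the labels give to $v$. Every other value occupies at most half of the expander for $v$. By (1), a constant fraction of the edges of this expander at such vertices are bad. Hence
$$\text{all but an }O(\phi)\text{ fraction of the labels agree with }e,\qquad\text{and so }\nu(e)=O(\phi).\tag{4}$$

*The new system.* For a vertex $u$, consider the vertices within distance $\Lambda$. Let $\mathcal A_u$ and $\mathcal B_u$ be the spans of the $\alpha_T$ and the $\beta_T$ of their tests. Let $\mathcal W_u$ be the span of the forms of their variables and of all $\alpha\beta$ with $\alpha\in\mathcal A_u$, $\beta\in\mathcal B_u$. Add a variable $y_{u,G}$ with form $G$ for every $G\in\mathcal W_u$.

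Write $\partial_u(H)=y_{u,G+H}-y_{u,G}$, with a fresh uniform $G\in\mathcal W_u$ each time. A *short walk* is a random walk whose length is uniform in $\{0,\dots,\Lambda-1\}$. The tests of $\Sigma'$ are the mixture of four lists, in which all choices are uniform:

1. $\partial_u(H)-y_{u,H}$, for a vertex $u$ and $H\in\mathcal W_u$.
2. $\partial_u(\alpha\beta)$, for a vertex $u$, $\alpha\in\mathcal A_u$, and $\beta\in\mathcal B_u$.
3. $\partial_u(H)-\partial_{u'}(H)$, where $u,u'$ are the ends of a random walk of length uniform in $\{1,\dots,2\Lambda\}$, and $H\in\mathcal W_u\cap\mathcal W_{u'}$.
4. $\partial_u(F_v)-y_v$, where $v$ is the variable of a vertex coming from $U$, and $u$ ends a short walk from that vertex.

On the forms, each test evaluates to $0$ or to $\alpha\beta$. Each is specified by a vertex and one of a fixed number $O_\Lambda(1)$ of equally likely choices. So $\Sigma'$ is a system of size $O_\Lambda(s)$.

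*Local decoding.* Let $\psi_u$ be a linear function on $\mathcal W_u$ nearest to $G\mapsto e'_{u,G}$, at distance $\delta_u$. By list 1 and Theorem 2.4, $\mathbb E\,\delta_u=O(\nu')$. For each $H$, the value of $\partial_u(H)$ on $e'$ is $\psi_u(H)$ except with probability $2\delta_u$.

If $\psi_u(\alpha\beta)$ is not identically zero on $\mathcal A_u\times\mathcal B_u$, then it is non-zero with probability at least $1/4$. By list 2, this happens for an $O(\nu')$ fraction of vertices. Replace $\psi_u$ by $0$ at those vertices, which keeps $\mathbb E\,\delta_u=O(\nu')$. Distinct linear functions differ on at least half of their domain, so list 3 gives
$$\Pr[\psi_u\ne\psi_{u'}\text{ on }\mathcal W_u\cap\mathcal W_{u'}]=O(\nu').\tag{5}$$

The *opinion* of $u$ about a vertex $x$ within distance $\Lambda$ is the assignment $v\mapsto\psi_u(F_v)$ to the scope of $x$. It is a legal label, because $\psi_u(\alpha_T\beta_T)=0$. Let $\sigma(x)$ be the most likely opinion at the end of a short walk from $x$. It has probability at least $p^{-4}$. Define $\phi$ and $e$ from this $\sigma$.

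*Counting bad edges.* Consider the walk $u_0,\dots,u_\ell$ of list 3. Let $Y$ count the bad steps $(u_i,u_{i+1})$ such that $i<\Lambda$, $\ell-1-i<\Lambda$, the opinion of $u_0$ about $u_i$ is $\sigma(u_i)$, and the opinion of $u_\ell$ about $u_{i+1}$ is $\sigma(u_{i+1})$. If $Y>0$, the event in (5) occurs.

Given $\ell$, $i$, and the step, the two remaining parts of the walk are independent. Summing over their lengths gives
$$\mathbb E\,Y\ge\frac{\Lambda^2}{2\Lambda}\,\phi\,p^{-8}.$$
Apply (1) to the function that gives the fraction of bad edges at each vertex. It shows that two steps with $t$ steps between them are both bad with probability at most $\phi^2+0.9^t\phi$. So $\mathbb E\,Y^2=O(\Lambda\phi+\Lambda^2\phi^2)$, and
$$\Pr[Y>0]\ge(\mathbb E\,Y)^2/\mathbb E\,Y^2=\Omega(\min\{\Lambda\phi,1\}).$$
For small $c_0$, (5) now gives $\phi=O(\nu'/\Lambda)$. By (4), $\nu(e)\le\nu'/2$ once $\Lambda$ is large.

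Finally, in list 4 each vertex $u$ occurs with at most three times its uniform probability. So $e'_v\ne\psi_u(F_v)$ with probability $O(\nu')$. Hence $e'_v$ differs from the label for only an $O(p^4\nu')$ fraction of the vertices coming from $U$. Together with (4), this gives the second bound. ∎

### 4.2 The Verification Theorem

**Theorem 4.3 (Linear-size local verification, formal).** *There is a constant $C\ge1$ with the following property. Given a power of two $D\ge2$, one can construct in time $D^{O(1)}$ dimensions $m_1,m_2$ and a system of size at most $CK$, where $K=m_1m_2$. The system has a list $\mathcal O$ of $K$ variables whose forms are the entries of $AB$, and a list $\mathcal G$ of at most $K/D$ variables called anchors. Every error $e$ satisfies*
$$\operatorname{wt}(e|_{\mathcal O})\le\tfrac14+C\big(\nu(e)+\operatorname{wt}(e|_{\mathcal G})\big).$$

*Proof.* Take the cascade of Theorem 3.2. We fix $\rho$ near the end, and until then hidden constants do not depend on it.

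*Balancing the cascade.* Put $\theta=3d\rho$ and $n_i=\lceil\theta^iK\rceil$. Since $\rho^iK\ge|\mathcal F_i|\ge1$, we have $n_i\le2\theta^iK$. Suppose inductively that $\mathcal F_i$ has been brought to length $n_i$. Duplicate members of $\mathcal F_{i+1}$ so that each copy is used in at most $\lceil1/\rho\rceil$ expressions. This gives at most $\rho^{i+1}K+\rho dn_i\le n_{i+1}$ members, and we pad with zero forms to length $n_{i+1}$.

Let $S_i$ be the $n_i\times n_{i+1}$ matrix of coefficients in the expressions for $\mathcal F_i$. For every vector $x$,
$$\operatorname{wt}(S_ix)\le\frac2\rho\cdot\frac{n_{i+1}}{n_i}\operatorname{wt}(x)\le12d\operatorname{wt}(x).\tag{6}$$
Write $\Pi_i=S_i\cdots S_{k-1}$, with $\Pi_k=I$.

*The anchors.* Let $t=4(12d)^k$. Take a $(2t)^{-1/2}$-expander on $[n_k]$. Let $Ex$ list the encodings, in a good code, of the restrictions of $x$ to all neighborhoods. Then $E$ has $n_kt^{O(1)}$ rows, each with $t^{O(1)}$ non-zero entries. If $\operatorname{wt}(x)\ge1/t$, then by (1) at least half of the restrictions are non-zero. So for a constant $c_1>0$,
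$$\operatorname{wt}(x)\ge1/t\quad\Longrightarrow\quad\operatorname{wt}(Ex)\ge c_1.\tag{7}$$
The anchors $\mathcal G$ have the forms $E\mathcal F_k$.

*The invariant.* For $i=k,\dots,0$ we build a system $\Sigma_i$ that contains $\mathcal G$ and variables $\mathcal O_i$ with forms $\mathcal F_i$. With $C_1=\max\{12C_0,2/c_0\}$, every error of $\Sigma_i$ will satisfy
$$\operatorname{dist}_i(e):=\min_x\big[\operatorname{wt}(e|_{\mathcal O_i}-\Pi_ix)+\operatorname{wt}(e|_{\mathcal G}-Ex)\big]\le C_1\nu(e).\tag{8}$$

Suppose that a system satisfies (8) with $\kappa C_1$ in place of $C_1$, where $\kappa\ge2$. We can *repair* it at the cost of a factor $\kappa^{O(1)}$ in size. Apply Lemma 4.2 $\lceil\log_2(2\kappa)\rceil$ times, with $U$ the mixture of $\mathcal O_i$ and $\mathcal G$. Let $e'$ be an error of the resulting system, and put $\nu'=\nu(e')$. If $\nu'>c_0$, then (8) holds because $\operatorname{dist}_i\le2$. Otherwise, decoding round by round gives $e$ with $\nu(e)\le\nu'/(2\kappa)$. The changes on $U$ form a geometric series with sum at most $2C_0\nu'$. Hence
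$$\operatorname{dist}_i(e')\le\operatorname{dist}_i(e)+6C_0\nu'\le C_1\nu' .$$

*The systems.* For $\Sigma_k$, compute each anchor from $\mathcal O_k$ by its own chain of $t^{O(1)}$ partial sums, with one test per addition. Take $x=e|_{\mathcal O_k}$. Every anchor where $e$ differs from $Ex$ has a failing test in its chain, so $\operatorname{dist}_k(e)\le t^{O(1)}\nu(e)$. After repair, the size is $s_k\le n_kt^{O(1)}\le K(\theta d^{O(1)})^k$.

To get $\Sigma_i$ from $\Sigma_{i+1}$, add a chain of at most $d+1$ variables and tests for each member of $\mathcal F_i$. The first variable has the product as its form and is tested alone. Each later one adds a multiple of a variable of $\mathcal O_{i+1}$. The last variables of the chains form $\mathcal O_i$. Take the mixture of the old and new tests.

Then $\operatorname{wt}(e|_{\mathcal O_i}-S_ie|_{\mathcal O_{i+1}})=O(d)\nu(e)$. With (6) and the invariant for $\Sigma_{i+1}$, this gives $\operatorname{dist}_i(e)\le O(d)C_1\nu(e)$. After repair, the size is $s_i\le d^{O(1)}(s_{i+1}+n_i)$.

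So for a constant $a$ independent of $\rho$,
$$s_0\le d^aK\sum_{i=0}^k(\theta d^a)^i,\qquad|\mathcal G|\le K(\theta d^a)^k .$$
Since $d=O(\log(1/\rho))$, we can fix $\rho$ with $\theta d^a\le1/2$. Then $s_0=O(K)$ and $|\mathcal G|\le K/D$.

*Soundness.* We use $\Sigma_0$ with $\mathcal O=\mathcal O_0$. Let $x$ attain the minimum in (8). If $\operatorname{wt}(x)<1/t$, then $\operatorname{wt}(\Pi_0x)\le1/4$ by (6), so $\operatorname{wt}(e|_{\mathcal O})\le1/4+C_1\nu(e)$. Otherwise (7) gives $c_1\le\operatorname{wt}(e|_{\mathcal G})+C_1\nu(e)$. In that case the right side of the claimed bound is at least $1$ for large $C$. ∎

## 5 Rigid Matrices of Polynomial Rank

Let $n$ be the requested dimension, and put $N=\lfloor\sqrt n\rfloor$ and $r=\lfloor n^\varepsilon\rfloor$. We choose positive rational constants $c$, $\delta$, $\varepsilon$ in this order, each sufficiently small, and assume that $n$ is large. We call an $n\times n$ matrix *rigid* if $\mathcal R_r>\delta n^2$.

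The argument has two algorithms.

- The *verifier* is a deterministic RAM. It receives untrusted *hints*, and trusted *advice* that depends only on $n$ and is computable in time $\operatorname{poly}(n)$. It reads all parameters, constraint lists, codes, and graphs from the advice, so its program depends on none of them.
- The *prover* runs in deterministic time $\operatorname{poly}(n)$ with an NP oracle. When we say that it *finds* something, we allow it to stop and output a rigid matrix instead.

**Lemma 5.1.** *Let $X$ be a given matrix with at most $n$ rows and columns, and let $I$ be a list of at most $n$ of its rows. The prover finds a factored matrix $\tilde X$ of width $r$ with $\operatorname{wt}((X-\tilde X)|_I)\le4\delta$.*

*Proof.* Repeat the rows and columns of $X|_I$ cyclically to get an $n\times n$ matrix $X^*$. Suppose that $X^*$ is $\delta$-close to a matrix $Y$ of rank at most $r$. For each column of $X$, and each row that occurs in $I$, choose a uniformly random copy in $X^*$. Let $\tilde X$ be the corresponding submatrix of $Y$, with zeros in all other rows.

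Weight the entries of $X$ by their frequency in $X^*$. The expected error of $\tilde X$ is then at most $\delta$. These weights are at least a quarter of the frequencies in $X|_I$, so a suitable $\tilde X$ exists. The prover searches for one with the oracle. If there is none, then $X^*$ is rigid. ∎

### 5.1 From Computations to Matrix Product Sparsity

Fix an oblivious nondeterministic machine $\mathcal M$ that never leaves its accepting state. Fix also an input length of at most $N^{1.3}$. In this subsection, "accepts" means "accepts within $N^2$ steps".

**Lemma 5.2.** *There is a constant $C_2\ge2$, depending only on $\mathcal M$, such that the following holds. Given an input $x$, with advice and a hint of length at most $N^{1.1}$, the verifier runs in time $N^{1.9}$. It either rejects or outputs a factored matrix $X_0$ of width at most $r^{C_2}$, with both dimensions between $N$ and $\tilde O(N)$.*

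1. *If $\mathcal M$ does not accept $x$, every output has $\operatorname{wt}(X_0)\ge c$.*
2. *If $\mathcal M$ accepts $x$, the prover finds a hint that gives an output with $\operatorname{wt}(X_0)\le c/4$.*

*Proof.* *The tableau.* Describe a tape cell by $O(1)$ bits that give its symbol and, if the head is there, the state. A blank cell without a head is all zero. As in [HPV77], cut the tapes into blocks of $N$ cells and time into $N$ epochs of $N$ steps. In each epoch, each head stays within three consecutive blocks, which are known in advance.

Row $i$ of the tableau holds these blocks before and after epoch $i$, with their $j$th cells in column $j$. Each column of the row also holds a flag that is $0$ exactly when the epoch ends in the accepting state. Finally, the row holds the nondeterministic choices and the wire values of a circuit of size $\tilde O(N)$ that checks the epoch and the flags. Pad with zeros and repeated rows to size $h\times h$, where $N\le h=\tilde O(N)$.

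Let $\mathbb K$ be a prime field with $100h\le|\mathbb K|\le200h$, and let $H=\{1,\dots,h\}\subset\mathbb K$. For a constant $a$, the machine accepts $x$ if and only if some $X:H^2\to\mathbb K^a$ satisfies
$$\Phi(X(i,\cdot))=0\quad(i\in H),\qquad\Psi(X(\cdot,j),\xi(j))=0\quad(j\in H).\tag{9}$$
The three objects in (9) are as follows.

- $\Phi$ consists of $h$ quadratic polynomials, each with $O(1)$ terms. They express the gates, the output of the circuit, and that values are Boolean.
- $\xi(j)\in\mathbb K^{O(N^{0.3})}$ lists the $j$th cells of the blocks that hold the input and the heads initially. It is zero for $j>N$.
- $\Psi$ consists of $O(N)$ linear equations, each with at most two terms. They say that each block begins an epoch as it was last left, or with its initial contents, and that the flag of epoch $N$ is zero.

*Making it robust.* Extend $\xi$ to $\mathbb K$ by polynomials of degree less than $h$. A *table* is a map $(X,Y):\mathbb K^2\to\mathbb K^a\times\mathbb K$. A row is *valid* if its components have degree at most $2h$ and $Y|_H=\Phi(X|_H)$. A column is *valid for $\xi'$* if its components have degree at most $2h$, $Y|_H=0$, and $\Psi(X|_H,\xi')=0$. Column $j$ is *valid* if it is valid for $\xi(j)$.

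A solution of (9) gives a table with all rows and columns valid. To get it, interpolate $X$ in both variables, and let $Y(i,\cdot)$ interpolate $\Phi(X(i,\cdot)|_H)$ for every $i\in\mathbb K$.

Conversely, let $\gamma$ be a small constant. Suppose that two tables are $O(\gamma)$-close, and that all but an $O(\gamma)$ fraction of the rows of the first and of the columns of the second are valid. Replace the invalid rows and columns by zero. Theorem 2.5, applied to each component, gives a table $T$ of degree at most $2h$ in each variable that is $O(\gamma)$-close to both.

Distinct polynomials of degree at most $2h$ agree on at most $2\%$ of $\mathbb K$. So most rows of $T$ equal those of the first table, and most columns equal those of the second. Thus more than half of the rows and columns of $T$ are valid. Each equation in the definition of validity has degree at most $4h$ in the row or column index, so all rows and columns of $T$ are valid. Restricting $T$ to $H^2$ solves (9).

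*The verifier.* Encode each table symbol, and the vector $\xi'$, with good binary codes. By fast interpolation, circuits of size $\tilde O(N)$ recognize encoded valid rows, and encoded pairs of a column and a vector $\xi'$ for which it is valid. In the second circuit, repeat the encoding of $\xi'$ until it is about as long as the column. Apply Theorem 2.6 with parameter $\gamma$ to both circuits, and then identify the repeated input variables. The two constraint lists are part of the advice.

The hint consists of factored matrices $\tilde P_1,\tilde P_2$ of width $r$, whose non-zero entries are read as $1$. Column $i\in\mathbb K$ of $\tilde P_1$ is an assignment to the first list, meant for table row $i$. Column $j$ of $\tilde P_2$ is an assignment to the second list, meant for table column $j$.

The verifier computes the encodings of all $\xi(j)$, in time $\tilde O(N^{1.6})$. It rejects if they differ from the corresponding rows of $\tilde P_2$ in more than a $20\delta$ fraction of entries. Otherwise it forms three $0/1$ matrices with $|\mathbb K|$ columns. The first two record the constraints violated by $\tilde P_1$ and by $\tilde P_2$. The third has a $1$ at $((i,b),j)$ if $\tilde P_1$ and $\tilde P_2$ disagree on bit $b$ of table symbol $(i,j)$. The output $X_0$ is the mixture of their rows. Fact 2.1 gives the bounds on width and time; for the third matrix, apply it separately to each of the $O(\log N)$ values of $b$.

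*Correctness.* Suppose that the verifier does not reject and $\operatorname{wt}(X_0)<c$. Take $c$ and $\delta$ small in terms of $\gamma$ and $\kappa$. By Markov's inequality, all but a $\gamma$ fraction of the columns of $\tilde P_1$ and $\tilde P_2$ violate less than a $\kappa$ fraction of their constraints. Their input parts are then $\gamma$-close to valid encodings.

For all but an $O(\gamma)$ fraction of $j$, the encoding of the vector $\xi'$ so obtained is $O(\gamma)$-close to that of $\xi(j)$, which forces $\xi'=\xi(j)$. The third matrix and the distance of the symbol code show that the two decoded tables are $O(\gamma)$-close. Hence $\mathcal M$ accepts $x$.

If $\mathcal M$ accepts $x$, the prover obtains honest assignments $P_1,P_2$ with its oracle. It applies Lemma 5.1 to each. The list $I$ is the mixture of the variable occurrences in the constraints, the table bits, and (for $P_2$) the bits that encode $\xi$. The error on each of these lists is at most $20\delta$. So the verifier does not reject, and $\operatorname{wt}(X_0)=O(\delta)\le c/4$. ∎

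### 5.2 Halving the Matrix

**Lemma 5.3.** *Let $X$ be a factored $n_1\times n_2$ matrix of width at most $r^{C_2}$, where $n_1\le n_2\le N^{1.1}$ and $N^{1.8}\le n_1n_2\le\tilde O(N^2)$. With advice for these dimensions and a hint, both of length $\tilde O(N^{1.1}r)$, the verifier runs in time $\tilde O(N^2/r)$. It either rejects or outputs a factored matrix $X'$ of width $2r$ with at most $n_1n_2/2$ entries. The dimensions of $X'$ are at most $N^{1.1}$ and depend only on $n,n_1,n_2$.*

1. *If $\operatorname{wt}(X)\ge c$, every output has $\operatorname{wt}(X')\ge c$.*
2. *If $\operatorname{wt}(X)\le c/4$, the prover finds a hint that gives an output with $\operatorname{wt}(X')\le c/4$.*

*Proof.* Let $C$ be the constant of Theorem 4.3, and put $g=8C$. We may assume that $c\le1/(24C)$ and $\delta\le c/400$.

*Reducing the size.* Take $\lambda$-expanders on the rows and on the columns, where $\lambda^2=c^2/(64g)$. Their tensor product is a $\lambda$-expander of constant degree on the entries. Let $Y_{ij}=1$ if at least a $c/2$ fraction of the neighbors of $(i,j)$ are non-zero in $X$, and let $Y_{ij}=0$ otherwise.

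We apply (1) and Chebyshev's inequality. If $\operatorname{wt}(X)\ge c$, then at most a $4\lambda^2/c$ fraction of $Y$ is $0$. If $\operatorname{wt}(X)\le c/4$, then at most a $4\lambda^2/c$ fraction of $Y$ is $1$.

By Fact 2.1, $Y$ is factored with width $D=r^{O(1)}$. We pad so that $D$ is a power of two and $D\ge r^2$. The advice contains the system of Theorem 4.3 for this $D$. We take $\varepsilon$ small enough that its full description has length at most $N^{0.01}$.

Keep only the first $a_1m_1$ rows and $a_2m_2$ columns of $Y$, where $a_1=\lfloor n_1/(gm_1)\rfloor$ and $a_2=\lfloor n_2/m_2\rfloor$. Both $a_1$ and $a_2$ are at least $N^{0.6}$, so we keep between a $1/(2g)$ and a $1/g$ fraction of the entries. Since $8g\lambda^2/c=c/8$, we now have
$$\operatorname{wt}(X)\ge c\Rightarrow\operatorname{wt}(Y)\ge\tfrac12,\qquad\operatorname{wt}(X)\le\tfrac c4\Rightarrow\operatorname{wt}(Y)\le\tfrac c8 .$$

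*Reducing the width.* Cut $Y$ into $m_1\times m_2$ tiles $A_sB_t$, for $s\le a_1$ and $t\le a_2$. For variables $v$ and tests $T$ of the system, define
$$P[(s,v),t]=F_v(A_s,B_t),\qquad Q[T,t]=\beta_T(B_t).$$
The hint consists of factored matrices $\tilde P,\tilde Q$ of width $r$, with the same shapes. The verifier rejects if $\operatorname{wt}(\tilde Q-Q)>4\delta$, or if $\tilde P-P$ has weight more than $20\delta$ on the anchor rows. Otherwise it outputs the mixture $X'$ of the rows of
$$X_1[(s,T),t]=T\big(\tilde P[(s,\cdot),t]\big)-\alpha_T(A_s)\,\tilde Q[T,t]$$
and
$$X_2[(s,v),t]=\tilde P[(s,v),t]\qquad(v\in\mathcal O).$$

Every row of $X'$ is a linear combination of rows of $\tilde P$ and $\tilde Q$, so the width is $2r$. There are $a_2$ columns. Since $n_1=\tilde O(N)$, there are at most $4CKa_1\le N^{1.1}$ rows. The number of entries is at most $4CKa_1a_2\le4Cn_1n_2/g=n_1n_2/2$.

*Running time.* Everything but the anchor check takes time $N^{1.2}$. For an anchor $v$, the matrix $(F_v(A_s,B_t))_{s,t}$ is a product with inner dimension $Dm_2\le N^{0.01}$. Applying Theorem 2.2 to square blocks computes it in time $\tilde O(a_1a_2)$. The corresponding entries of $\tilde P$ take time $\tilde O(a_1a_2r)$. There are at most $K/D$ anchors, so the total is $\tilde O(n_1n_2r/D)=\tilde O(N^2/r)$.

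*Correctness.* Suppose that $\operatorname{wt}(X)\ge c$ and the verifier does not reject. Let $e_{s,t}=(\tilde P-P)[(s,\cdot),t]$ be the error on tile $(s,t)$. The average of $\nu(e_{s,t})$ is at most $\operatorname{wt}(X_1)+4\delta$. Averaging Theorem 4.3 over the tiles gives
$$\tfrac12\le\operatorname{wt}(Y)\le\operatorname{wt}(X_2)+\tfrac14+C\big(\operatorname{wt}(X_1)+24\delta\big)\le\tfrac38+3C\operatorname{wt}(X').$$
So $\operatorname{wt}(X')\ge1/(24C)\ge c$.

Now suppose that $\operatorname{wt}(X)\le c/4$. The prover applies Lemma 5.1 to $Q$ with all its rows. It applies the lemma to $P$ with the mixture of three lists: the anchor rows, the rows of $\mathcal O$, and the four rows used by each pair $(s,T)$. (Pad shorter tests with zero coefficients.) The error on each list is at most $20\delta$, so the verifier does not reject. The exact matrices $P,Q$ would give $X_1=0$. Hence $\operatorname{wt}(X_1)\le84\delta$ and $\operatorname{wt}(X_2)\le c/8+20\delta$, and both are at most $c/4$. ∎

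### 5.3 The Main Result

*Proof of Theorem 1.1.* We begin with $\mathbb F=\mathbb F_p$.

*The full verifier.* The verifier $\mathcal V$ applies Lemma 5.2. It then applies Lemma 5.3, transposing when needed, until fewer than $N^{1.8}$ entries remain. This takes $O(\log N)$ rounds. It writes out the last matrix and accepts if its weight is less than $c$.

The running time is $\tilde O(N^2/r)$. The advice and the sequence of hints each fit in $\ell=\lceil N^{1.2}\rceil$ bits, and we pad both to this length. The two lemmas give:

- (a) If $\mathcal V$ accepts $x$ with some hint, then $\mathcal M$ accepts $x$.
- (b) If $\mathcal M$ accepts $x$ within $N^2$ steps, then the prover outputs either a hint with which $\mathcal V$ accepts $x$, or a rigid matrix.

*The machine.* We now choose $\mathcal M$, following [FS16, CLW20]. Identify hints with integers in $[0,2^\ell)$. An input is a pair $(\mathsf a,w)$, where $\mathsf a$ has $\ell$ bits and $0\le w\le2^\ell$. The machine runs $\mathcal V$ with $\mathsf a$ as the advice. It accepts if $w=2^\ell$. For $w<2^\ell$, it accepts if and only if

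- $\mathcal V$ rejects the input $(\mathsf a,0)$ with hint $w$, and
- $\mathcal V$ accepts the input $(\mathsf a,w+1)$ with some hint.

The program of $\mathcal V$ does not depend on $\mathcal M$ or on the constants. So we can fix an oblivious machine $\mathcal M$ for this task first, and then choose $c,\delta,\varepsilon$. From now on, $\mathsf a$ is the correct advice for $n$. If $\mathcal M$ accepts $(\mathsf a,w)$, it does so within $\tilde O(N^2/r)\le N^2$ steps.

*Finding a rigid matrix.* Call $w$ *provable* if $\mathcal V$ accepts $(\mathsf a,w)$ with some hint. This is an NP predicate. By (a), if $w<2^\ell$ is provable, then so is $w+1$.

We claim that $0$ is not provable. If it were, with hint $w_0$, then $w_0$ would be provable by induction. By (a), $\mathcal M$ would accept $(\mathsf a,w_0)$. This would mean that $\mathcal V$ rejects $(\mathsf a,0)$ with hint $w_0$, a contradiction.

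If $2^\ell$ is not provable, set $w=2^\ell$. Otherwise, binary search with the oracle finds $w$ such that $w$ is not provable and $w+1$ is. In both cases $\mathcal M$ accepts $(\mathsf a,w)$, and no hint makes $\mathcal V$ accept it. By (b), running the prover on this input produces a rigid matrix $M$. The whole procedure takes time $\operatorname{poly}(n)$.

*Extension fields.* Suppose that $M=Y+S$ over $\mathbb F_{p^j}$. Apply an $\mathbb F_p$-linear projection onto $\mathbb F_p$ to every entry. This fixes $M$, adds no non-zero entries to $S$, and multiplies the rank of $Y$ by at most $j$. So $M$ has rigidity more than $\delta n^2$ over $\mathbb F_{p^j}$ at rank $r/j\ge n^{\varepsilon/2}$.

*Distance near $1/2$.* Let $p=2$ and $\gamma>0$, and let $k$ be a large constant. Construct a rigid $M$ of dimension $m=\lfloor n^{1/k}\rfloor$, and define
$$M'[(i_1,\dots,i_k),(j_1,\dots,j_k)]=\sum_{t=1}^kM[i_t,j_t].$$
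Suppose that $Y$ agrees with $M'$ on more than a $1/2+\gamma/2$ fraction of entries. Consider the $m\times m$ submatrices of $Y$ obtained by fixing all pairs $(i_t,j_t)$ but one, and their complements. Impagliazzo's proof of the XOR lemma [Imp95] shows that, for $k=k(\gamma,\delta)$, a majority of $O_{\gamma,\delta}(1)$ of them is $\delta$-close to $M$. By Fact 2.1, $Y$ must have rank $m^{\Omega(1)}=n^{\Omega(1)}$. Since $m^k=(1-o(1))n$, padding $M'$ with zeros gives rigidity at least $(1/2-\gamma)n^2$ at rank $n^{\Omega(1)}$. ∎

### 5.4 Consequences for Polynomials and Circuits

*Proof of Corollary 1.2.* We may assume that $\gamma<1/4$. On $m$ bits, let the truth table of $f$ be the matrix of Theorem 1.1 with $n=2^{\lfloor m/2\rfloor}$ and $\delta=1/2-\gamma$. If $m$ is odd, $f$ ignores the last bit, which we fix to its best value. Then $f\in\mathsf E^{\mathsf{NP}}$.

Every monomial is a matrix of rank at most one. So a polynomial of degree at most $\kappa m$ has rank at most $\sum_{i\le\kappa m}\binom mi$. This is at most $n^\varepsilon$ for small $\kappa$, which proves the first claim.

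A depth-$h$ $\mathsf{AC}^0[\oplus]$ circuit of size $s$ agrees on $3/4$ of its inputs with a polynomial of degree $O(\log s)^{h-1}$. This follows from Razborov's approximation [Raz87], with error $1/8$ at the top gate and $1/(8s)$ at every other gate. Hence $\log s=\Omega(m^{1/(h-1)})$. ∎
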